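\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{{\rm i}}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\ep}{\epsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\sL}{\mathsf L}
\newcommand{\sD}{\mathsf D}
\newcommand{\pp}{\mathsf p}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\dist}{\operatorname{dist}}
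\newcommand{\app}{{\rm app}}

\begin{document}

\title[Instability of Stokes waves of any amplitude]{Co-periodic instability and growth of Sobolev norms\\ for Stokes waves of any amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two-dimensional gravity water waves of infinite depth near a Stokes wave, under perturbations with the period of the wave. We prove that every smooth wave of the global branch, which runs from still water to the wave of extreme form, is Lyapunov unstable. For all large $s$ there are data arbitrarily close to the wave in $H^s$ whose solutions become arbitrarily large in $H^s$, while staying close to its translates in $H^{s-1}$. There is no restriction on the amplitude and no spectral assumption, so the result covers the waves which are spectrally stable. For almost every wave, a perturbation of size $\delta$ achieves this growth within time $\delta^{-9s}$.

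The proof has three parts: $(1)$ the construction of two short waves, riding on the Stokes wave, whose resonant drift compresses the surface particles exponentially; $(2)$ an arithmetic choice of their wave numbers which excludes all destabilizing four-wave interactions; $(3)$ an almost conserved wave action, which keeps these two waves coherent unless the Sobolev norm has already grown.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A perfect fluid in irrotational motion fills, under unit gravity, the region $\{(x,y)\in\T\times\R:\ y<\eta(t,x)\}$, where $\T=\R/2\pi\Z$. Let $\Phi$ be the velocity potential, with $\nabla\Phi\to0$ as $y\to-\infty$, and let $\psi$ be its trace on the free surface. The pair $u=(\eta,\psi)$ obeys the Zakharov--Craig--Sulem system \cite{Zak,CS}
\begin{equation}\label{WW}
\pa_t\eta=G(\eta)\psi,\qquad
\pa_t\psi=-\eta-\frac12\psi_x^2+\frac12\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{1+\eta_x^2},
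\end{equation}
where $G(\eta)\psi=(\Phi_y-\eta_x\Phi_x)|_{y=\eta}$ is the Dirichlet--Neumann operator. We write $(V,B)=\nabla\Phi|_{y=\eta}$ for the velocity of the surface particles. The elevation $\eta$ has zero average and $\psi$ is defined modulo constants. We denote by $H^s$ the space of such pairs with both components in $H^s(\T)$, and by $\|\cdot\|_s$ its norm.

Berti, Feola and Pusateri \cite{BFP} proved that near the rest state the system \eqref{WW} is integrable up to degree four, as predicted in \cite{DZ,CW}. Consequently data of size $\varepsilon$ in $H^s$ remain of size $\varepsilon$ for times of order $\varepsilon^{-3}$. Behind such results lies the question whether periodic gravity waves can be stable \emph{for all times}. The natural candidates are the Stokes waves, that is, the even periodic traveling waves $S(x-ct)$. Small Stokes waves are unstable to long modulations. But when the perturbation has the period of the wave, this instability is absent, and numerical computations indicate that most waves of small and moderate steepness are spectrally stable.

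In this paper we show that none of these waves is stable in high Sobolev norms.

\subsection{Main results}
Let $(c_a,S_a)$, $a\ge0$, be the global branch of smooth $2\pi$-periodic Stokes waves recalled in Theorem \ref{branch}. It starts from $S_0=0$ and approaches the wave of extreme form as $a\to\infty$.

\begin{theorem}{\bf (Instability of Stokes waves)}\label{main}
There is $s_0>0$ with the following property. For every $a\ge0$, $s\ge s_0$, $\delta>0$ and $R>0$ there are a time $T$ and a solution $u\in C^\infty([0,T]\times\T)$ of \eqref{WW} such that
\begin{equation}\label{growth}
\|u(0)-S_a\|_s\le\delta,\qquad \|u(T)\|_s\ge R,
\end{equation}
and
\begin{equation}\label{close}
\sup_{0\le t\le T}\ \inf_{y\in\T}\|u(t)-S_a(\cdot+y)\|_{s-1}\le\delta .
\end{equation}
\end{theorem}

Thus no neighborhood of a wave of the branch has a bounded forward orbit in $H^s$. By \eqref{close}, the growth is a transfer of energy to high frequencies, and it takes place while the solution is still as close as we wish to a Stokes wave in every lower norm.

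Theorem \ref{main} follows by density from a quantitative statement. Here ``almost every'' refers to Lebesgue measure in the analytic parameters of Theorem \ref{branch}.

\begin{theorem}{\bf (Time of growth)}\label{time}
For almost every $a$, and for all $s\ge s_0$ and $R>0$, there is $\delta_0>0$ such that for $0<\delta\le\delta_0$ the conclusions of Theorem \ref{main} hold with $T\le\delta^{-9s}$.
\end{theorem}

We add some comments on these statements.

\begin{enumerate}
\item The instability is \emph{nonlinear}. Unstable eigenvalues play no role in it. When they exist, as for steep waves, we choose the data so as to avoid them.

\smallskip
\item Near rest, the quadratic part of the velocity which transports high frequencies averages to the constant $\frac1\pi\sum n|n||u_n|^2$, where the $u_n$ are the complex wave amplitudes. This is a key cancellation in \cite{BFP}. We show that it fails on a Stokes wave, where the averaged quadratic drift can be nonconstant and have attracting zeros. Its size is governed by the explicit number $\Gamma$ in \eqref{numbers}.

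\smallskip
\item The equations have no external parameter. The amplitude of the Stokes wave is our only continuous parameter, and it is used up in creating the resonance we want. The unwanted resonances are avoided by the choice of an integer (Lemma \ref{arith}).

\smallskip
\item The solution depends on $\delta$, $R$ and $s$. We do not construct a single solution with unbounded norm, nor a singularity. The index $s_0$ is a large absolute constant which we have not computed.
\end{enumerate}

We use two known results. The first is due to Buffoni, Dancer and Toland \cite{BDT}, see also \cite[Chapters 9--11]{BT}. Analyticity with values in all Sobolev spaces follows from their statement by the smoothing property of Nekrasov's equation.

\begin{theorem}[Global branch]\label{branch}
There is a continuous path $a\in[0,\infty)\mapsto(c_a,S_a)$, $S_a=(\eta_0,\psi_0)\in C^\infty$, such that $S_a(x-c_at)$ solves \eqref{WW} and the following hold.
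\begin{itemize}
\item[(1)] $\eta_0$ is even, $\psi_0$ is odd, $V<c_a$ on the surface, and $S_a\ne0$ for $a>0$.
\item[(2)] For small $a$, $S_a=a(\cos x,\sin x)+O(a^2)$ and $c_a=1+a^2/2+O(a^3)$.
\item[(3)] Near each point, after a continuous monotone change of parameter, the speed and the conformal parametrization of the surface are real analytic functions of the parameter, with values in every Sobolev space.
\item[(4)] As $a\to\infty$ the fluid at the crest approaches stagnation relative to the wave.
\end{itemize}
\end{theorem}

\begin{theorem}[Local existence \cite{Wu,ABZ,dP}, cf.\ {\cite[Theorem 1.3]{BFP}}]\label{local}
Smooth data generate a unique maximal smooth solution of \eqref{WW}, which depends continuously on the data and can be continued as long as $\|u(t)\|_7$ stays bounded. The Taylor coefficient $\mathfrak a=1+B_t+VB_x$ is positive.
\end{theorem}

\subsection{Literature}
\emph{Long time existence.} Beyond \cite{BFP}, lifespans of order $\varepsilon^{-5}$, and of order $\varepsilon^{-N}$ on special open sets, are obtained for nonresonant small data by He, Xiao and Cao \cite{HXC}. Global solutions were constructed by Iooss, Plotnikov and Toland \cite{IPT} (standing waves) and by Feola and Giuliani \cite{FG} (quasi-periodic traveling waves).

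\smallskip
\emph{Stability of Stokes waves.} The Benjamin--Feir instability in deep water was proved in \cite{NS,BMV}, and its nonlinear version by Chen and Su \cite{ChS}. See \cite{HC,UM} for unstable manifolds and \cite{FD} for arbitrary amplitude in finite depth. All these works rest on unstable spectrum. For co-periodic perturbations, the computations of Longuet-Higgins \cite{LH}, Tanaka \cite{Ta} and MacKay and Saffman \cite{MS} indicate spectral stability below the first maximum of the energy, apart from narrow windows created by collisions of eigenvalues. See also \cite{DP}. Theorem \ref{main} shows that here spectral stability does not lead to nonlinear stability.

\smallskip
\emph{Growth of Sobolev norms.} Arbitrarily large growth from small data was found for the cubic Schr\"odinger equation in \cite{CKSTT}, and for a quasilinear model by Maspero and Murgante \cite{MM}. The work closest to ours is that of Langella, Maspero, Murgante and Terracina \cite{LMMT}. They prove the analogue of Theorem \ref{main} near the flat surface, for water waves with constant vorticity $\gamma\ne0$ and $\gamma^2/g$ rational. Two ideas that we use come from \cite{MM,LMMT}: a pair of modes can create a transport field with attracting zeros, and one may argue under the assumption that the norm has not yet grown. Their resonance requires nonzero vorticity, and their normal form requires small amplitude. For the underlying linear mechanism see \cite{CdV,RR}. The amplification of short waves by compression of the surface goes back to Longuet-Higgins and Stewart \cite{LHS}.

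\subsection{Strategy of the proof}

\emph{Step 1: The spectrum of a Stokes wave.} Surface particles pass through the crests with a frequency $\rho$. A short wave of wave number $j$ has, as seen by these particles, a mean frequency $\Lambda(j)\sim\pp|j|^{1/2}$, where $\pp>0$ depends on the Stokes wave. In Section \ref{sec:spec} we construct these short waves for any amplitude and complete them to a basis.

\smallskip
\emph{Step 2: Two resonant short waves.} In Section \ref{sec:res} we choose large wave numbers $k_1,k_2$ and move slightly along the branch, so that
\[
\Lambda(k_2)-\Lambda(k_1)=\rho .
\]
The beat of the two waves is then synchronized with the passage of the particles through the crests.

\smallskip
\emph{Step 3: Compression of the surface.} In Sections \ref{sec:waves} and \ref{sec:app} we build an approximate solution in which these two waves have a small amplitude $\s$. Their Stokes drift is modulated both by the beat and by the Stokes wave. By resonance, a suitable particle phase obeys $\dot\varphi\approx-\gamma\sin\varphi$ with $\gamma\gg\s^2$. Hence some arcs of particles contract exponentially.

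\smallskip
\emph{Step 4: Long time control.} In Section \ref{sec:stab} we show that a true solution follows the approximate one up to time $\s^{-2}$, unless its $H^s$ norm reaches $R$ earlier. While the norm is below $R$, losses of derivatives can be absorbed by interpolation, so no paradifferential reduction is needed.

\smallskip
\emph{Step 5: Growth.} If the norm has not reached $R$, we place a much shorter wave packet on a contracting arc. Its frequency is multiplied by the compression factor, and Theorem \ref{time} follows (Section \ref{sec:growth}).

\section{Functional setting}

\subsection{The linearized equations}
For complex valued pairs we set
\[
\cW(f,g)=\int_\T(f_1g_2-f_2g_1),\qquad [f,g]=-\ii\,\cW(f,\bar g).
\]
The system \eqref{WW} is Hamiltonian with respect to $\cW$, and $[\cdot,\cdot]$ is an indefinite Hermitian form. The vector field and the map $u\mapsto(V,B)$ are smooth from $H^r$ to $H^{r-1}$ for $r\ge3$, and
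\begin{equation}\label{shape}
d_\eta G(\eta)[\dot\eta]\psi=-G(\eta)(B\dot\eta)-\pa_x(V\dot\eta),
\end{equation}
see \cite{Lannes}. We write $D=-\ii\pa$. If $\eta$ is smooth and $x=X(\al)$ is an increasing diffeomorphism of $\T$, then
\[
X'\,(G(\eta)w)\circ X=\cG(w\circ X),\qquad \cG=|D|+\text{a smoothing operator},
\]
and $\cG$ is symmetric. Indeed $\cG=|D|$ in the conformal parametrization, and a change of variable modifies the Hilbert transform by an operator with smooth kernel.

Let $u$ be a smooth solution and let $X(t,\al)$ follow the particles, $X_t=V(t,X)$. In terms of
\begin{equation}\label{good}
\zeta=X_\al\,\dot\eta\circ X,\qquad w=(\dot\psi-B\dot\eta)\circ X,
\end{equation}
the linearization of \eqref{WW} at $u$ takes, by \eqref{shape}, the form
\begin{equation}\label{lin}
\pa_t\zeta=\cG w,\qquad \pa_tw=-p^2\zeta,\qquad p^2=\frac{\mathfrak a\circ X}{X_\al}.
\end{equation}

\subsection{Coordinates adapted to a Stokes wave}
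Let $(c,S)$ be a wave of the branch, with surface velocity $(V_0,B_0)$. Put $U=c-V_0>0$ and $\rho=2\pi/\int_\T U^{-1}dx$, and let $X$ be the odd diffeomorphism of $\T$ with $\rho X'=U\circ X$. In the frame of the wave the particles move according to $\dot\al=-\rho$. Let $\cT:(\dot\eta,\dot\psi)\mapsto(\zeta,w)$ be the symplectic map \eqref{good} for this $X$ and $B=B_0$. The unknown $v=\cT(u(t,\cdot+ct)-S)$ solves
\begin{equation}\label{eqv}
\pa_tv=\cF(v)=\cA v+\cF_2(v,v)+\cF_3(v,v,v)+\cdots,\qquad
\cA=\begin{pmatrix}\rho\pa_\al&\cG\\-p^2&\rho\pa_\al\end{pmatrix}.
\end{equation}
Here $p=p(\al)>0$ is even and the $\cF_m$ are the symmetric Taylor coefficients of $\cF$. With $\langle\cdot\rangle$ the average over $\T$ and $\mathsf z=X+\ii\,\eta_0\circ X$ the parametrized surface, we define
\begin{equation}\label{numbers}
\pp=\langle p\rangle,\quad \beta(\al)=\frac1\rho\int_0^\al(p-\pp),\quad
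\kappa=\frac{\langle p^2\rangle-\pp^2}{2\rho},\quad
\Gamma=\Big\langle\frac{e^{\ii(\al+\rho\beta/\pp)}}{|\mathsf z'|^4}\Big\rangle .
\end{equation}
Reversibility means that the antilinear involution $\cS(\zeta,w)(\al)=(\overline{\zeta(-\al)},-\overline{w(-\al)})$ satisfies $\cS\cA=-\cA\cS$ and $\cS\cF_m(f_1,\dots,f_m)=-\cF_m(\cS f_1,\dots,\cS f_m)$.

We call \emph{elementary} any finite composition of $\pa_\al$, of $\cG$, and of multiplications by smooth functions determined by $S$. By induction from \eqref{shape}, each $\cF_m(f_1,\dots,f_m)$ is a finite sum of expressions built from the components of the $f_i$ by products and elementary operators. The same is true of the Taylor coefficients of $V$. Transposing the outermost operator gives
\begin{equation}\label{trees}
\begin{aligned}
\cW(\cF_2(f_1,f_2),f_3)&=\sum\int \sL f_1\,\sL f_2\,\sL f_3,\\
\cW(\cF_3(f_1,f_2,f_3),f_4)&=\sum\int \sL(\sL f_{i_1}\sL f_{i_2})\,\sL f_{i_3}\,\sL f_4 .
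\end{aligned}
\end{equation}
Here each $\sL$ stands for some elementary operator applied to a component, and $(i_1,i_2,i_3)$ is a permutation of $(1,2,3)$.

\subsection{Parameters}\label{sec:par}
The construction depends on a large number $\la$. We put
\begin{equation}\label{par}
\ep=\tfrac1{100},\qquad L=\la^{5\ep},\qquad \s=\la^{-2s},\qquad N=\s^{-\ep_0},\qquad s\ge s_0=7+20/\ep_0,
\end{equation}
so that $N\ge\la^{40}$. Constants implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on the Stokes wave, on $s$ and on $R$, but not on $\la$.

We write $f=\cO(\s^m)$ if $f=O(N^C\s^m)$ with an \emph{absolute} exponent $C$. For functions this refers to the $H^5$ norm, unless another norm is indicated. Only finitely many such exponents occur, and we fix $\ep_0\in(0,1)$ so small that $N^C\le\s^{-1/10}$ for all of them.

A quantity is \emph{negligible} if it is $O(\la^{-\infty})$, in every Sobolev norm in the case of a function. We write $f\equiv g$ if $f-g$ is negligible. Series whose successive terms gain a fixed power of $\la$ are summed asymptotically, by truncation at an order which tends slowly to infinity with $\la$.

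\section{The spectrum of a Stokes wave}\label{sec:spec}

In this section we construct a system of modes for $\cA$, see Proposition \ref{modes}. The parameter $a$ ranges in a compact interval of an analytic parametrization, and all estimates are uniform in $a$. We regard $\cA$ as an operator on $L^2_0\times\dot H^{1/2}$. It is the sum of $\rho\pa_\al$ and an operator of order $1/2$, so $\cA+\ii\mu$ is Fredholm of index zero for every $\mu$.

\subsection{Short waves}
We write $v^+=v$ and $v^-=\bar v$. Phases of the following kind also appear in \cite{AB}.

\begin{lemma}{\bf (Approximate eigenfunctions)}\label{quasi}
There are $J>0$, a real classical symbol, smooth in $a$,
\begin{equation}\label{Lambda}
\Lambda(\xi)=\pp|\xi|^{1/2}+\kappa\sgn\xi+O(|\xi|^{-1/2}),
\end{equation}
and functions $v_j=\cS v_j$, $|j|\ge J$, of the form
\begin{equation}\label{vj}
v_j=e^{\ii(j\al+|j|^{1/2}\beta)}\begin{pmatrix}|j|^{1/4}A_1\\|j|^{-1/4}A_2\end{pmatrix},\qquad
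\begin{pmatrix}A_1\\A_2\end{pmatrix}=\frac{e^{\ii\sgn(j)\phi(\al)}}{\sqrt{4\pi p}}\begin{pmatrix}1\\-\ii p\end{pmatrix}+O(|j|^{-1/2}),
\end{equation}
where $\phi$ is real and $A_1,A_2$ are symbols of order zero in $(\al,j)$. With $\Omega_j=\Lambda(j)-\rho j$ they have the following properties.
\begin{itemize}
\item[(i)] $(\cA+\ii\Omega_j)v_j=O(|j|^{-\infty})$ in $C^\infty$, and $[v_j,v_j]=1$.
\item[(ii)] The form $[\cdot,\cdot]$ is $O((|j|+|l|)^{-\infty})$ on any two distinct functions $v_j^\pm$, $v_l^\pm$.
\item[(iii)] If $P_j^\pm=\pm[\,\cdot\,,v_j^\pm]v_j^\pm$ and $P=\sum_{j,\pm}P_j^\pm$, then ${\rm Id}-P$ is smoothing.
\end{itemize}
\end{lemma}

\begin{proof}
On functions of the form \eqref{vj}, $\cG$ acts as $\sgn(j)D$ up to $O(|j|^{-\infty})$. With $\sD=\rho\pa_\al+\ii\Omega$, the eigenvalue equation becomes $\zeta=p^{-2}\sD w$, $\sD p^{-2}\sD w+\sgn(j)Dw=0$. We substitute
\[
w=\exp\Big(\ii j\al+\frac\ii\rho\int_0^\al(\varpi-\langle\varpi\rangle)\Big),\qquad \Omega=\langle\varpi\rangle-\rho j .
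\]
Then $\sD w=\ii\varpi w$, and the equation reads
\[
\varpi^2=p^2|j|+\sgn(j)\rho^{-1}p^2(\varpi-\langle\varpi\rangle)+\ii\rho p^2(\varpi/p^2)'.
\]
It is solved recursively by a series in powers of $|j|^{-1/2}$,
\[
\varpi=p|j|^{1/2}+\sgn(j)\frac{p(p-\pp)}{2\rho}-\frac{\ii\rho p'}{2p}+\cdots,
\]
whose terms satisfy $\overline{\varpi(-\al)}=\varpi(\al)$. We sum it by Borel's lemma, remove the rapidly decaying average of $\zeta$, and normalize. Since $\cA$ is skew for $[\cdot,\cdot]$, the imaginary part of $\langle\varpi\rangle$ is $O(|j|^{-\infty})$, and we discard it. This proves (i).

If $|j|$ and $|l|$ are not comparable, (ii) follows by nonstationary phase. If they are comparable and the two frequencies differ by at least $\rho/2$, it follows from (i) and skewness. There remains $[v_j,\bar v_l]$ with $|\Omega_j+\Omega_l|<\rho/2$. Here the phase has derivative $(|j|^{1/2}+|l|^{1/2})p/\rho+O(1)$, so it is again nonstationary.

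For (iii), replace $j$ by $-j$ in the sum of the $P_j^-$. By Poisson summation, the kernel of $\sum_jP_j^\pm$ is, modulo a smooth kernel, an oscillatory integral with phase $\xi(\al-\al')\pm|\xi|^{1/2}(\beta(\al)-\beta(\al'))$. The substitution $\xi\mapsto\xi\pm|\xi|^{1/2}(\beta(\al)-\beta(\al'))/(\al-\al')$ turns it into the kernel of a pseudodifferential operator. By \eqref{vj} its principal symbol is
\[
\frac12\begin{pmatrix}1&\pm\ii p^{-1}|\xi|^{1/2}\\ \mp\ii p|\xi|^{-1/2}&1\end{pmatrix}.
\]
The two symbols add up to the identity, so $P$ is elliptic. By (ii), $P({\rm Id}-P)$ is smoothing, and (iii) follows.
\end{proof}

\begin{lemma}{\bf (Large eigenvalues)}\label{large}
If $|\mu|$ is large and $-\ii\mu$ is an eigenvalue of $\cA$, then $\mu$ is within $|\mu|^{-4}$ of one of the numbers $\pm\Omega_j$. If $|j|$ is large and $|\Omega_j+\Omega_l|\gtrsim|j|^{-3}$ for all $l$, then the disc $|\mu-\Omega_j|\le|j|^{-7/2}$ contains exactly one such $\mu$. It is real, the eigenvalue is simple, and $\mu$ and the normalized eigenfunction differ from $\Omega_j$ and $v_j$ by $O(|j|^{-\infty})$.
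\end{lemma}

\begin{proof}
For $\mu$ at distance at least $|\mu|^{-4}$ from all $\pm\Omega_j$, set
\[
\mathcal E(\mu)=\sum_{j,\pm}\frac{P_j^\pm}{\ii(\mu\mp\Omega_j)}+\frac{{\rm Id}-P}{\ii\mu}.
\]
By Lemma \ref{quasi}, $\mathcal E(\mu)$ is $O(|\mu|^{-1})$ on $C^\infty$, and $(\cA+\ii\mu)\mathcal E(\mu)-{\rm Id}$ is smoothing and $O(|\mu|^{-1})$. Hence the range of $\cA+\ii\mu$ contains $C^\infty$, the operator is invertible, and its inverse is $\mathcal E(\mu)+O(|\mu|^{-2})$. Integrating over the boundary of the disc, we find that the Riesz projection is $P_j^+ +o(1)$, so it has rank one. By Lemma \ref{quasi}(i) it maps $v_j$ to $v_j+O(|j|^{-\infty})$. The form $[\cdot,\cdot]$ is positive on this eigenfunction, so $\mu$ is real.
\end{proof}

\subsection{Diophantine waves}

\begin{definition}{\bf (Diophantine wave)}\label{dio}
A parameter $a_0>0$ is \emph{Diophantine} if at $a_0$:
\begin{itemize}
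\item[(D1)] $\Gamma$ and the derivatives in $a$ of $c$, $\pp/\rho$ and $\kappa/\rho$ are nonzero;
\item[(D2)] the eigenvalue $0$ of $\cA$ has algebraic multiplicity two, and all other eigenvalues are simple and do not belong to $\ii\rho\Z$;
\item[(D3)] $\dist\big((\Lambda(j)+\Lambda(l))/\rho,\Z\big)\ge(|j|+|l|)^{-3}$ for all but finitely many $(j,l)$.
\end{itemize}
\end{definition}

\begin{proposition}\label{generic}
Almost every parameter is Diophantine.
\end{proposition}

The proof is in Appendix \ref{app}. From now on we fix a Diophantine $a_0$ and consider parameters with $|a-a_0|\lesssim\la^{-1/2}$. For these, (D3) persists, up to a factor $2$, when $|j|,|l|\lesssim L$. We define the \emph{modes} as follows, with $J_0$ a large constant.
\begin{itemize}
\item For $|j|>L$ we keep $v_j^\pm$ and $\Omega_j$. For $J_0\le|j|\le L$ we replace them by the exact eigenfunctions and frequencies of Lemma \ref{large}, without changing notation.
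\item Differentiating the equation of the Stokes wave in $x$ and in $a$ gives the \emph{zero modes} $u_0=\cT\pa_xS$ and $u_0^*=-\cT\pa_aS/\pa_ac$. They satisfy $\cA u_0=0$ and $\cA u_0^*=u_0$. They span the generalized kernel, so $\cW(u_0^*,u_0)\ne0$.
\item Finitely many eigenvalues remain at $a_0$. They are simple, and we continue them to $a$. Those with ${\rm Re}\,\nu\ne0$ give the \emph{hyperbolic modes} $\mathsf h_\nu$, with $\cA\mathsf h_\nu=\nu\mathsf h_\nu$ and $\mathsf h_{\bar\nu}=\overline{\mathsf h_\nu}$. The others stay imaginary and give further pairs $v_j^\pm$, with $\cA v_j=-\ii\Omega_jv_j$ and $[v_j,v_j]=1$.
\end{itemize}
Let $\cJ$ be the set of all labels $j$. In formulas involving wave numbers, the finitely many modes of the last two items count as having wave number $0$. The \emph{frequency} $\mu_{\mathbf b}$ of a mode $\mathbf b$ is $\pm\Omega_j$ for $v_j^\pm$, $0$ for a zero mode, and $\ii\nu$ for $\mathsf h_\nu$. The coefficient $c_{\mathbf b}(f)$ of $f$ is $\pm[f,v_j^\pm]$ for $v_j^\pm$, and is given by the Riesz projections for the other modes.

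\begin{proposition}{\bf (Expansion in modes)}\label{modes}
We have $f=\sum c_{\mathbf b}(f)\mathbf b+Ef$, where $E$ is a negligible smoothing operator. For $j,l\in\cJ$ with $|j|,|l|\le L$,
\begin{equation}\label{lowdio}
\dist(\Omega_j,\rho\Z)\gtrsim(1+|j|)^{-3},\qquad|\Omega_j+\Omega_l|\gtrsim(1+|j|+|l|)^{-3}.
\end{equation}
\end{proposition}

\begin{proof}
The bounds \eqref{lowdio} follow from (D2) and (D3). By Lemmas \ref{quasi} and \ref{large}, $E$ is smoothing, uniformly in $\la$. Distinct Riesz projections annihilate each other, so by Lemma \ref{quasi}(ii) the operator $E^2-E$ is negligible. As $\la\to\infty$, $E$ converges in norm to the identity minus the sum of all Riesz projections of $\cA$ at $a_0$. This limit is a compact projection which commutes with $\cA$ and whose range contains no eigenvector. It therefore vanishes. So $\|E\|\to0$, and $E$ is negligible.
\end{proof}

In particular, if $\mu\in\R$ and $f=\cO(1)$ in $H^{10}$, division by $\ii(\mu-\mu_{\mathbf b})$ gives
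\begin{equation}\label{divide}
f\equiv(\cA+\ii\mu)g+\sum_{|\mu_{\mathbf b}-\mu|\le\la^{-3}}c_{\mathbf b}(f)\mathbf b,\qquad g=\cO(1)\ \text{in }H^6 .
\end{equation}

\section{Two resonant short waves}\label{sec:res}

Let $d$ be a large integer. We define $\la=(\pp d/2\rho)^2$, with $\pp$ and $\rho$ evaluated at $a_0$.

\begin{lemma}{\bf (Choice of the wave numbers)}\label{arith}
There are integers $k_1\in[\la,\la+\la^{1/8}]$ and $k_2=k_1+d$, and a parameter $a_*=a_0+O(\la^{-1/2})$, such that at $a_*$
\begin{equation}\label{reson}
\Lambda(k_2)-\Lambda(k_1)=\rho
\end{equation}
and
\begin{equation}\label{nonres}
|\Omega_j+\Omega_l-\Omega_b-\Omega_{b'}|\ge\la^{-2}
\end{equation}
whenever $b,b'\in\{k_1,k_2\}$, $|j|,|l|>L$, $|j+l-b-b'|\le L$ and $\{j,l\}\ne\{b,b'\}$. Near $a_0$, the derivative in $a$ of $(\Lambda(k_2)-\Lambda(k_1))/\rho$ is bounded away from zero.
\end{lemma}

\begin{proof}
For real $k=k_1\in[\la,\la+\la^{1/8}]$, equation \eqref{reson} reads
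\[
\frac\pp\rho\big(\sqrt{k+d}-\sqrt k\big)+O(\la^{-1})=1 .
\]
The last assertion follows from (D1). So the equation has a unique solution $a(k)=a_0+O(\la^{-1/2})$, and along it
\begin{equation}\label{ak}
\frac d{dk}\log\frac\pp\rho=\frac1{2k}+O(\la^{-3/2}),\qquad |a'(k)|\asymp\la^{-1}.
\end{equation}
Fix $b-k,\ b'-k\in\{0,d\}$ and $m=j+l-b-b'$. We study, at $a=a(k)$, the divisor
\[
\mathcal D=\rho^{-1}\big(\Lambda(j)+\Lambda(l)-\Lambda(b)-\Lambda(b')\big)-m .
\]
If $|\mathcal D|\le1$, then $(j,l)/k$ is within $o(1)$ of a solution of $|x|^{1/2}+|y|^{1/2}=2$, $x+y=2$. Up to order, these solutions are $(1,1)$ and $(9/4,-1/4)$. We show that in each case at most one integer $k$ violates \eqref{nonres}. This leaves at most $O(L)\ll\la^{1/8}$ bad integers, and proves the lemma.

\smallskip\noindent
{\sc Sidebands.} Write $j,l=\frac12(b+b'+m)\pm h$, with $h\in\frac12\Z$ and $0\le h=o(\la)$. If $m=0$, then $|\mathcal D|\asymp\la^{-3/2}|h^2-(b-b')^2/4|$, and \eqref{nonres} holds. If $m\ne0$, then
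\[
\mathcal D=-\frac{\pp}{4\rho}h^2k^{-3/2}(1+o(1))-m+O(|m|\la^{-1/2}),
\]
and this expansion can be differentiated. A violation forces $\frac\pp{4\rho}h^2k^{-3/2}=|m|(1+o(1))$. In this region \eqref{ak} gives
\[
\pa_h\mathcal D=-\frac{2|m|}h(1+o(1)),\qquad \pa_k\mathcal D=\frac{|m|}k(1+o(1)).
\]
If $(k,h)$ and $(\tilde k,\tilde h)$ are violations with $k\ne\tilde k$, the mean value theorem gives $|h-\tilde h|\asymp|m|^{1/2}\la^{-1/4}|k-\tilde k|$. This number lies in $(0,\frac12)$, which is impossible.

\smallskip\noindent
{\sc Benjamin--Feir quartets.} Write $j=\frac94k+h$, with $h\in\frac14\Z$. By \eqref{Lambda},
\[
\mathcal D=\frac\pp\rho\,g-\frac{2\kappa}\rho-m+O(\la^{-1/2}),\qquad g=\sqrt j+\sqrt{j-b-b'-m}-\sqrt b-\sqrt{b'},
\]
and the derivatives of the remainder in $h$ and $k$ are $O(\la^{-3/2})$. We have $\pa_hg\asymp\la^{-1/2}$, so a violation forces $|h|\lesssim L\la^{1/2}$. The function $g$ is homogeneous of degree $1/2$ in $(k,h,d,m)$ and vanishes for $h=d=m=0$. Its leading term is thus $k^{-1/2}$ times a linear form in $(h,d,m)$, whence
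\[
g=O(L),\qquad \pa_kg=-\frac g{2k}+O(L^2\la^{-3/2}).
\]
By \eqref{ak} the leading terms cancel in the derivative of $\pp g/\rho$. Therefore, by (D1),
\[
|\pa_k\mathcal D|=2|\pa_a(\kappa/\rho)\,a'(k)|+O(L^2\la^{-3/2})\asymp\la^{-1}.
\]
Two violations with $k\ne\tilde k$ would give $|h-\tilde h|\asymp\la^{-1/2}|k-\tilde k|\in(0,\frac14)$, which is impossible.
\end{proof}

Only $j,l=O(\la)$ can make the left side of \eqref{nonres} small. So the bound persists, up to a factor $2$, for $|a-a_*|\le\s$. We restrict $a$ to this interval. We write $k=(k_1,k_2)$, $\sqrt k=(\sqrt{k_1},\sqrt{k_2})$ and $\omega^0=(\Omega_{k_1},\Omega_{k_2})$.

\section{Oscillating functions and homological equations}\label{sec:waves}

Interactions on a Stokes wave do not conserve wave numbers. The class introduced in this section provides a substitute for this conservation law.

\begin{definition}{\bf (Waves)}
Let $K\in\Z$, $\Delta\in\R$ and $1\le h\le\la^\ep$. A function $f$ is a \emph{wave of type $(K,\Delta)$, width $h$ and size $M$} if
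\[
f=e^{\ii(K\al+\Delta\beta)}A,\qquad |\pa_\al^rA|\le C_rMh^r\quad\text{for all }r\ge0 .
\]
When the size is not specified, it is $\cO(1)$. A \emph{frequency} of $f$ is any real number $\mu=\pp\Delta-\rho K+O(1)$. The type is \emph{regular} if $|\Delta|\le c_0|K|+O(1)$, where $c_0=(4\|\beta'\|_\infty+1)^{-1}$.
\end{definition}

All types below satisfy $|K|+\Delta^2\lesssim N$. The mode $v_j$ is a wave of regular type $(j,|j|^{1/2})$, width $1$ and frequency $\Omega_j$. Types and frequencies add under products.

\begin{lemma}\label{nonstat}
Let $f$ be a wave of type $(K,\Delta)$, width $h$ and frequency $\mu$.
\begin{itemize}
\item[(i)] The Fourier modes $e^{\ii l\al}$ for which the distance from $\mu+\rho l$ to the range of $\Delta p$ is $\gtrsim|\Delta|+h\la^\ep$ contribute a negligible part of $f$. In particular, if $\mu=O(1)$, then $\int f$ is negligible unless $|\Delta|+|K|\lesssim\la^{2\ep}$.
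\item[(ii)] If the type is regular, elementary operators preserve the type and the width. If moreover $|K|\ge h\la^\ep$, then $\cG f\equiv\sgn(K)Df$.
\end{itemize}
\end{lemma}

\begin{proof}
The phase in the integral defining $\hat f(l)$ has derivative
\[
K-l+\Delta\beta'=\rho^{-1}\big(\Delta p-(\mu+\rho l)\big)+O(1),
\]
and its higher derivatives are $O(|\Delta|)$. Integration by parts gives (i). For a regular type it also gives $\hat f(l)=O(M(1+|l-K|/h)^{-\infty})$ when $|l-K|\ge|K|/2$. On the other Fourier modes, $\cG-\sgn(K)D$ is smoothing. So the $r$-th derivative of $(\cG-\sgn(K)D)f$ is $O(Mh^{r+2}(1+|K|/h)^{-\infty})$, and (ii) follows.
\end{proof}

\begin{lemma}{\bf (Homological equations)}\label{homol}
Let $f$ be a wave of regular type $(K,\Delta)$, width $1$ and frequency $\mu$, and let $1\le h\le\la^\ep$.
\begin{itemize}
\item[(i)] If $|K|\ge\la^\ep$ and $\big||\Delta|-|K|^{1/2}\big|\gtrsim\la^{\ep/2}$, then $f\equiv(\cA+\ii\mu)g$ for a wave $g$ of the same type and width. If $\Delta=O(1)$ and $f$ has size $M$, the two components of any such $g$ have sizes $M$ and $M/|K|$, up to negligible terms.
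\item[(ii)] If $K\asymp\la$ and $|\Delta-K^{1/2}|\lesssim h$, then
\[
f\equiv(\cA+\ii\mu)g+\sum_{|m|\le\la^{2\ep}}c_mv_{K+m},\qquad |c_m|\le\cO(1)(1+|m|/h)^{-r}\ \text{for all }r,
\]
with $g$ of type $(K,\Delta)$ and width $h$.
\item[(iii)] If $|K|+|\Delta|\lesssim h$, then $f\equiv\sum c_{\mathbf b}(f)\mathbf b$, where the sum is over the modes of wave number $|l|\le\la^{2\ep}$, and $|c_{\mathbf b}(f)|\le\cO(1)(1+|l|/h)^{-r}$ for all $r$.
\end{itemize}
Conversely, any sum of modes with coefficients bounded as in (ii) or (iii) is a wave of type $(K,\Delta)$ and width $h$.
\end{lemma}

\begin{proof}
(i) Let $\sD=\rho\pa_\al+\ii\mu$. The equation for $g=(\zeta,w)$ is equivalent to
\[
\zeta=p^{-2}(\sD w-f_2),\qquad (\sD p^{-2}\sD+\cG)w=f_1+\sD(p^{-2}f_2).
\]
On amplitudes, $\sD$ acts as $\ii\Delta p+\rho\pa_\al+O(1)$. So by Lemma \ref{nonstat}(ii) the scalar operator acts as $|K|-\Delta^2+\Delta Q_1+Q_2$, where $Q_1,Q_2$ are differential operators with bounded smooth coefficients. The hypothesis gives $||K|-\Delta^2|\gtrsim\la^{\ep/2}(1+|\Delta|)$. Hence each term of the Neumann series gains a factor $\la^{-\ep/2}$. This proves existence, uniqueness up to negligible terms, and the size bounds. The averages of all these functions are negligible.

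(ii) Regard $f$ as a wave of type $(K,K^{1/2})$ and width $h$, with amplitude $(K^{1/4}A_1,K^{-1/4}A_2)$. On $(A_1,A_2)$ the operator $\cA+\ii\mu$ acts as
\[
K^{1/2}\begin{pmatrix}\ii p&1\\-p^2&\ii p\end{pmatrix}
\]
plus an operator which multiplies sizes by $O(h)$. This matrix has eigenvectors $(1,\ii p)$ and $(1,-\ii p)$, with eigenvalues $2\ii pK^{1/2}$ and $0$. Split the amplitude accordingly. Divide the first part by its eigenvalue and put the result in $g$. The second part is a scalar function times the leading amplitude of $v_K$. Expand this function as $\sum c_me^{\ii m\al}$ and drop the negligible terms with $|m|>\la^{2\ep}$. By \eqref{vj}, the $m$-th term gives $c_mv_{K+m}$ up to a relative error $O((1+|m|)\la^{-1/2})$. What remains of $f$ is a wave of the same type and width, whose size is smaller by a factor $O(h^3\la^{-1/2})$. Now iterate.

(iii) We have $\|f\|_r\le\cO(1)h^r$ and $|c_{\mathbf b}(f)|\lesssim(1+|l|)^{1-r}\|f\|_r$. Apply Proposition \ref{modes}.

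The converse is immediate from \eqref{vj}.
\end{proof}

\section{The approximate solution and the motion of the particles}\label{sec:app}

\subsection{The approximate solution}
As in Grenier's approach to instability \cite{Gr}, we use an approximation of high order. For $n\in\Z^2$ let $|n|=|n_1|+|n_2|$, and let $e_1,e_2$ be the unit vectors.

\begin{proposition}{\bf (Two short waves on a Stokes wave)}\label{approx}
For $|a-a_*|\le\s$ there are a real vector $\omega=\omega^0+\cO(\s^2)$ and a real function
\[
v^\app(\theta)=\sum_{m=1}^{30}\s^m\sum_{|n|\le m,\ m-|n|\ {\rm even}}e^{-\ii n\cdot\theta}v_{m,n},\qquad\theta\in\T^2,
\]
both continuous in $a$, such that $v_{1,e_i}=v_{k_i}$, each $v_{m,n}$ is a wave of type $(n\cdot k,n\cdot\sqrt k)$ and width $1$, and
\begin{equation}\label{resid}
\omega\cdot\pa_\theta v^\app-\cF(v^\app)=\cO(\s^{31})\qquad\text{in }C^1(\T^2;H^6).
\end{equation}
\end{proposition}

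\begin{proof}
Write $\omega=\omega^0+\sum_{m\ge2}\s^m\omega^{(m)}$. We construct by induction $v_{m,n}=\cS v_{m,n}=\overline{v_{m,-n}}$ and real $\omega^{(m-1)}$. The equation at order $m$ is
\[
(\cA+\ii n\cdot\omega^0)v_{m,n}+\ii\,n\cdot\omega^{(m-1)}v_{1,n}\equiv f_{m,n},
\]
where $f_{m,n}=-\cS f_{m,n}$ is already known. All types $(n\cdot k,n\cdot\sqrt k)$ are regular. So $f_{m,n}$ is a wave of this type, of width $1$ and frequency $n\cdot\omega^0$. By conjugation we may assume $n_1+n_2\ge0$.

If $n_1+n_2\ge2$, or if $n_1+n_2=0$ and $n\ne0$, then $||\Delta|-|K|^{1/2}|\gtrsim\la^{1/4}$, and Lemma \ref{homol}(i) applies.

If $n=0$, we use Lemma \ref{homol}(iii) with $h=1$. By parity $\cW(f_{m,0},u_0)=0$, so $f_{m,0}$ has no component along $u_0^*$. The component along $u_0=\cA u_0^*$ is in the range of $\cA$, and the other frequencies are bounded away from zero.

If $n=(1-r,r)$, we use Lemma \ref{homol}(ii) with $h=1$ and $K=k_1+rd$. The divisors are
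\[
n\cdot\omega^0-\Omega_{K+l}=\rho l+(1-r)\Lambda(k_1)+r\Lambda(k_2)-\Lambda(K+l).
\]
They are $\gtrsim1$ in modulus for $l\ne0$, and of size $|r(r-1)|\la^{-1/2}$ for $l=0$. The only term that cannot be divided is thus the multiple of $v_{k_i}$ for $n=e_i$, and we absorb it in $\omega_i^{(m-1)}$.

Finally we symmetrize these identities by $\cS$, and for $n=0$ also by conjugation. This makes $\omega^{(m-1)}$ real and $\cS v_{m,n}=v_{m,n}$. For fixed $\la$ all operations are continuous in $a$. Taylor's formula gives \eqref{resid}.
\end{proof}

\subsection{The resonant drift}

\begin{proposition}{\bf (Compression of the surface)}\label{compress}
There is $a$, with $|a-a_*|\le\s$, with the following property. Let $u$ be a smooth solution of \eqref{WW} on $[0,\s^{-2}]$ such that $\|v(t)-v^\app(\omega t)\|_4\le\s^3$. Then the flow $x(t,y)$ of its velocity $V$, with $x(0,y)=y$, satisfies
\[
\min_y\pa_yx(\s^{-2},y)\le e^{-\la}.
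\]
\end{proposition}

\begin{proof}
{\sc Step 1. Averaging.} Expand $V=V_0+\s V_1+\s^2V_2+\cO(\s^3)$ in $C^1$. In the coordinate $\al$ the particles obey
\[
\dot\al=-\rho+\s F_1(\theta,\al)+\s^2F_2(\theta,\al)+\cO(\s^3),\qquad F_i=\frac{V_i\circ X}{X'},\qquad\theta=\omega t .
\]
The harmonics of $F_1$ and $F_2$ in $\theta$ are waves of type $(n\cdot k,n\cdot\sqrt k)$. The substitution $\al=\vartheta+\s Y_1(\theta,\vartheta)+\s^2Y_2(\theta,\vartheta)$ gives
\begin{equation}\label{aver}
\dot\vartheta=-\rho+\s^2Z(\theta,\vartheta)+\cO(\s^3)\quad\text{in }C^1,
\end{equation}
provided that, with $D_t=\omega^0\cdot\pa_\theta-\rho\pa_\vartheta$,
\[
D_tY_1\equiv F_1,\qquad D_tY_2+Z\equiv F:=F_2+Y_1\pa_\vartheta F_1 .
\]
On the amplitude of a harmonic with $n_1+n_2\ne0$, $D_t$ acts as $-\ii(n\cdot\sqrt k)p-\rho\pa_\vartheta+O(1)$, which we invert by a Neumann series. For $n=0$ and $n=\pm(-1,1)$ we use Fourier series in $\vartheta$. For $n=(-1,1)$ the divisor of $e^{\ii l\vartheta}$ is $\rho(l-d+1)+o(1)$, by \eqref{reson}. We keep the resonant terms in $Z$, and get $Y_1,Y_2=\cO(1)$ and
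\[
Z=Z_0+2\,{\rm Re}(Z_1e^{\ii\varphi}),\qquad\varphi=(d-1)\vartheta+\theta_1-\theta_2 .
\]
Here $Z_0=\cO(1)$ is a real constant, and $Z_1$ is the coefficient of $e^{\ii(d-1)\vartheta}$ in the harmonic $F_{(-1,1)}$ of $F$. We claim that
\begin{equation}\label{Z1}
Z_1=\frac{\la^2}\pi\,(\Gamma+o(1)).
\end{equation}

\smallskip\noindent
{\sc Step 2. The second order flow.} Let $\eta=\eta_0+\s\eta_1+\s^2\eta_2+\cdots$ and $\Phi=\Phi_0+\s\Phi_1+\s^2\Phi_2+\cdots$ be the Stokes expansion of the approximate solution in the moving frame. The $\Phi_i$ are harmonic below $\eta_0$, and they are determined by expanding the relation $\Phi(x,\eta)=\psi-cx$. On $y=\eta_0$ the boundary conditions give, at order two and up to negligible terms,
\begin{align*}
\pa_t\eta_2-\pa_x(U\eta_2)-G(\eta_0)\Phi_2&=-\pa_x\big(\eta_1\Phi_{1,x}+\tfrac12\eta_1^2\Phi_{0,xy}\big),\\
D_t\Phi_2+\mathfrak a\eta_2&=-\tfrac12|\nabla\Phi_1|^2-\eta_1\pa_y(D_t\Phi_1)-\tfrac14\eta_1^2\pa_y^2|\nabla\Phi_0|^2 .
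\end{align*}
Here $D_t=\pa_t+\nabla\Phi_0\cdot\nabla$, which on the surface agrees with the operator of Step 1. By \eqref{vj}, the traces of $\eta_1$, $\nabla\Phi_1$ and $D_t\nabla\Phi_1$ have sizes $\la^{1/4}$, $\la^{3/4}$ and $\la^{5/4}$. The harmonic $(-1,1)$ has wave number $d\asymp\la^{1/2}$, so for it both right sides have size $\la^{3/2}$. In the coordinate $\al$ the left sides are $\pa_t-\cA$ applied to $(X'\eta_2,\Phi_2)$. By Lemma \ref{homol}(i), this harmonic of $\eta_2$ and of $\nabla\Phi_2$ has size $\la^{3/2}$. Consequently
\[
V_2=\eta_1\Phi_{1,xy}+\Phi_{2,x}+\eta_2\Phi_{0,xy}+\tfrac12\eta_1^2\Phi_{0,xyy}
\]
has the same harmonic $(-1,1)$ as $\eta_1\Phi_{1,xy}$, up to $O(\la^{3/2})$.

\smallskip\noindent
{\sc Step 3. The Stokes drift.} Put $\xi=\la/X'$, $\varpi=\la^{1/2}p$ and $\chi=(1-\ii\eta_0')^{-1}$. Let $w_i$ be the second component of $v_{k_i}$. To leading order $\pa_xw_i=\ii\xi w_i$ and $G(\eta_0)w_i=\xi w_i$. So on the harmonic extension of $w_i$, evaluated at the surface, $\pa_x$ and $\pa_y$ act as $\ii\xi\chi$ and $\xi\chi$. With relative errors $O(\la^{-1/2})$, the harmonic $e_i$ therefore has
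\[
\eta_1=\frac{\ii\xi}\varpi w_i,\qquad \Phi_{1,xy}=\ii\xi^2\chi^2w_i,\qquad X'Y_1=-\frac{\xi\chi}\varpi w_i,\qquad \pa_xV_1=-\xi^2\chi w_i .
\]
Using ${\rm Re}(\chi^2+|\chi|^2)=2(1+\eta_0'^2)^{-2}$ and \eqref{vj}, we obtain
\[
F_{(-1,1)}=\frac{2\xi^3}{X'\varpi}{\rm Re}(\chi^2+|\chi|^2)\,\overline{w_1}w_2+O(\la^{3/2})
=\frac{\la^2}{\pi}\,\frac{e^{\ii(d\al+(\sqrt{k_2}-\sqrt{k_1})\beta)}}{|\mathsf z'|^4}+O(\la^{3/2}).
\]
Since $\sqrt{k_2}-\sqrt{k_1}=\rho/\pp+o(1)$, this proves \eqref{Z1}.

\smallskip\noindent
{\sc Step 4. Locking.} By \eqref{aver},
\[
\dot\varphi=\nu(a)-\gamma\sin(\varphi-\varphi_0)+\cO(\s^3)\quad\text{in }C^1,
\]
where $\varphi_0$ is a constant,
\[
\gamma=2(d-1)|Z_1|\s^2\asymp\la^{5/2}\s^2,\qquad \nu(a)=\rho-\Lambda(k_2)+\Lambda(k_1)+\cO(\s^2).
\]
The function $\nu$ is continuous, and by Lemma \ref{arith} it changes sign on $[a_*-\s,a_*+\s]$. Choose $a$ with $\nu(a)=0$. The trajectory starting at $\varphi_0$ then stays within $o(1)$ of $\varphi_0$, and along it the derivative of the flow is at most $e^{-\gamma t/2}$. The changes of variable between $x$ and $\vartheta$ are uniformly bi-Lipschitz, and $\gamma\s^{-2}\gg\la$.
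\end{proof}

\section{Long time control}\label{sec:stab}

We fix the parameter $a$ given by Proposition \ref{compress}, and assume without loss of generality that $R>\|S_{a_0}\|_s+1$. This section is devoted to the following alternative.

\begin{proposition}{\bf (Persistence of the two waves)}\label{persist}
There is a smooth solution $u$ of \eqref{WW} on an interval $[0,T]$ such that $e(t)=v(t)-v^\app(\omega t)$ satisfies
\[
\|e(0)\|_s\le\s,\qquad\sup_{[0,T]}\|e\|_4\le\s^6,\qquad\sup_{[0,T]}\|u\|_s\le R,
\]
and either $T\le\s^{-2}$ and $\|u(T)\|_s=R$, or $T=\s^{-2}$ and $\sup_{[0,T]}\|u\|_s<R$.
\end{proposition}

Let $\cL=\pa_t-d\cF(v^\app(\omega t))$. By the Hamiltonian structure,
\begin{equation}\label{ham}
\frac d{dt}\cW(f,g)=\cW(\cL f,g)+\cW(f,\cL g).
\end{equation}
We shall estimate $e$ by pairing it with approximate solutions of $\cL f=0$.

\subsection{Tangent directions}
We first separate the directions tangent to the approximate torus, as is usual in KAM theory \cite{BB}. Put
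\[
\tau_0=\cT\pa_x(S+\cT^{-1}v^\app),\qquad \tau_i=\s^{-1}\pa_{\theta_i}v^\app,\quad i=1,2 .
\]
Up to $\cO(\s)$, these real functions equal $u_0$ and $2\,{\rm Im}(e^{-\ii\theta_i}v_{k_i})$. We have
\begin{equation}\label{tang}
\cL\tau_i=\cO(\s^{30}),\qquad \cW(\tau_i,\tau_l)=\cO(\s^{30}).
\end{equation}
The first bound follows by differentiating \eqref{resid}. For the second, $\cW(\tau_i,\tau_l)$ is a trigonometric polynomial in $\theta$ of bounded degree, and integration by parts shows that it has zero average. By \eqref{ham} its derivative along $\omega$ is $\cO(\s^{30})$, and $|n\cdot\omega|\ge1$ for all bounded $n\ne0$.

Let $\mathcal Z$ be the span of $u_0,u_0^*,v_{k_1}^\pm,v_{k_2}^\pm$. There are real combinations $\tau_i^*(t)=\cO(1)$ of $u_0^*$ and the two functions ${\rm Re}(e^{-\ii\theta_i}v_{k_i})$ such that $\cW(\tau_i^*,\tau_l)=\delta_{il}$. We set
\[
\Pi f=f-\sum_{i=0}^2\cW(f,\tau_i)\tau_i^*,\qquad\text{so that}\qquad \cW(\Pi f,\tau_l)=0 .
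\]

\subsection{An almost invariant positive subspace}
Let $\cJ_N$ be the set of $j\in\cJ$ with $|j|\le N$ and $j\ne k_1,k_2$. The point of the next lemma is that no conjugate $\overline{\Psi_l}$ appears in \eqref{floq}.

\begin{lemma}\label{floquet}
For $j\in\cJ_N$ there is $\Psi_j(t)=e^{-\ii\Omega_jt}v_j+\cO(\s)$ such that $\cW(\Psi_j,\tau_i)=0$ for $i=0,1,2$, and
\begin{equation}\label{floq}
\cL\Psi_j=\sum_{l\in\cJ_N}M_{jl}\Psi_l+\sum_{N<|l|\le2N}M_{jl}v_l+\sum_{i=0}^2m_{ji}\tau_i+\cO(\s^3),
\end{equation}
with coefficients $M_{jl}(t),m_{ji}(t)=\cO(\s^2)$.
\end{lemma}

\begin{proof}
We first consider
\[
\widetilde\Psi_j=e^{-\ii\Omega_jt}\Big(v_j+\s\sum_{|n|=1}e^{-\ii n\cdot\theta}g_n+\s^2\sum_{|n|=0,2}e^{-\ii n\cdot\theta}g_n\Big).
\]
Let $\mu_n=\Omega_j+n\cdot\omega^0$. We would have $\cL\widetilde\Psi_j=\cO(\s^3)$ if $(\cA+\ii\mu_n)g_n\equiv-f_n$ for all $n$, where
\begin{align*}
f_n&=2\cF_2(v_{1,n},v_j),&&|n|=1,\\
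f_n&=2\cF_2(v_{2,n},v_j)+\sum_{n'+n''=n}\big(3\cF_3(v_{1,n'},v_{1,n''},v_j)+2\cF_2(v_{1,n'},g_{n''})\big),&&|n|=0,2 .
\end{align*}

\smallskip\noindent
{\sc Step 1. First order.} Let $n=\pm e_i$ and $b=k_i$. The relevant type is
\[
(K,\Delta)=(j\pm b,\ |j|^{1/2}\pm b^{1/2}).
\]
It is regular, except when the sign is $+$ and $|j+b|\lesssim\la^{1/2}$. Suppose first that it is regular, so that $f_n$ is a wave of this type. Among $|j|,b,|K|$ the largest is the sum of the other two, whence
\[
\big||\Delta|-|K|^{1/2}\big|\ge\tfrac12\min(|j|,b,|K|)^{1/2}.
\]
There are three cases.
\begin{itemize}
\item If $|j|,|K|\ge\la^\ep$, we use Lemma \ref{homol}(i).
\item If $|j|<\la^\ep$, we use Lemma \ref{homol}(ii) or its conjugate, with $h=\la^\ep$. The divisors lie in $\Omega_j+\rho\Z+O(\la^{2\ep-1/2})$. By \eqref{lowdio} they are $\gtrsim\la^{-3\ep}$.
\item If $|K|<\la^\ep$, then $K=j-b\ne0$ and $\mu_n=-\rho K+O(\la^{\ep-1/2})$. We use Lemma \ref{homol}(iii). By \eqref{lowdio} the divisors are $\gtrsim\la^{-6\ep}$.
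\end{itemize}
In all three cases there is a solution $g_n$ of type $(K,\Delta)$ and width $\la^\ep$.

In the exceptional case $\mu_n=O(\la^{1/2})$ and $\Delta\asymp\la^{1/2}$. Call a function \emph{fast} if it is $\cO(1)$ and, up to a negligible part, its Fourier modes $e^{\ii m\al}$ have $\mu_n+\rho m$ positive and $\asymp\la^{1/2}$. By Lemma \ref{nonstat}(i), waves of type $(K,\Delta)$ are fast. Elementary operators move Fourier modes by at most $\la^\ep$, up to negligible terms, so they preserve fast functions. Hence $f_n$ is fast. On fast functions, $(\rho\pa_\al+\ii\mu_n)^{-1}$ is $O(\la^{-1/2})$ and $\cA-\rho\pa_\al$ is $O(\la^{1/4})$ in $L^2\times\dot H^{1/2}$. A Neumann series gives a fast solution $g_n$.

\smallskip\noindent
{\sc Step 2. Second order.} For $|n|=0,2$ we define $g_n$ by \eqref{divide}. This leaves the components of $f_n$ along the modes with $|\mu_{\mathbf b}-\mu_n|\le\la^{-3}$, none of which is hyperbolic. We claim that
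\begin{equation}\label{claim}
\cW(f_n,v_l)\equiv0\qquad\text{if}\quad|\mu_n+\Omega_l|\le\la^{-3}.
\end{equation}
By \eqref{trees}, $\cW(f_n,v_l)$ is a finite sum of integrals of two kinds.

The first kind arises only in the exceptional case of Step 1. It is the integral of a function which is fast with respect to $\mu_{n''}$, times a wave of type $(l+n'\cdot k,\Delta')$, where $\Delta'=|l|^{1/2}+n'\cdot\sqrt k$. This wave has frequency $-\mu_{n''}=O(\la^{1/2})$. This forces $|l|=\la+O(\la^{1/2})$, so $\Delta'$ is bounded below by a constant. By Lemma \ref{nonstat}(i), the Fourier modes $e^{-\ii m\al}$ of the wave with $\mu_{n''}+\rho m\gtrsim\la^{1/2}$ are negligible. These are the only modes paired with the fast factor, so the integral is negligible.

The second kind is the integral of a wave of frequency $O(1)$ and type
\[
(K,\Delta)=\big(j+l+n\cdot k,\ |j|^{1/2}+|l|^{1/2}+n\cdot\sqrt k\big).
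\]
It is negligible unless $|K|+|\Delta|\lesssim\la^{2\ep}$. This condition is impossible if $n_1+n_2=2$. If $n_1+n_2=0$, it gives $|j|,|l|\lesssim\la^{4\ep}$ and then $n=0$, which contradicts \eqref{lowdio}. If $n_1+n_2=-2$, it gives $|j|,|l|\asymp\la$ and $|K|\le L$, which contradicts \eqref{nonres} because $j\ne k_1,k_2$. This proves \eqref{claim}.

Thus, up to $\cO(\s^3)$, the function $\cL\widetilde\Psi_j$ is a combination of the zero modes and of the $v_l$ with $|l|\le2N$, with coefficients $\cO(\s^2)$.

\smallskip\noindent
{\sc Step 3. Projection.} We show that $\cW(\widetilde\Psi_j,\tau_i)$ and its time derivative are $\cO(\s^2)$. The term of order zero is negligible. The term of order $\s$ has the form $\sum_{|n|\le2}\mathsf w_ne^{-\ii(\Omega_jt+n\cdot\theta)}$, and \eqref{ham} shows that $\mu_n\mathsf w_n\equiv0$. So it suffices to consider $|\mu_n|\le\la^{-3}$.

In that case the contributions to $\mathsf w_n$ with a fast factor are negligible as in Step 2. Indeed the other factor has frequency $O(\la^{1/2})$, so it must be $u_0$. The remaining contributions are integrals of waves of type $(j+n\cdot k,|j|^{1/2}+n\cdot\sqrt k)$. They are negligible unless both entries are $O(\la^{2\ep})$, which forces $n=0$ or $n\in\{-e_1,-e_2\}$. But then $\mu_n$ equals $\Omega_j$, $\Omega_j-\Omega_{k_1}$ or $\Omega_j-\Omega_{k_2}$, none of which is small.

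Now let $\Psi_j=\Pi\widetilde\Psi_j$. It differs from $\widetilde\Psi_j$ by an element of $\mathcal Z$ which is $\cO(\s^2)$, and $\cA$ preserves $\mathcal Z$ up to negligible terms. So \eqref{floq} holds with some $g=\cO(\s^2)$ in $\mathcal Z$ in place of the third sum. By \eqref{ham} and \eqref{tang}, $\cW(\cL\Psi_j,\tau_i)=\cO(\s^{30})$, and therefore $\cW(g,\tau_i)=\cO(\s^3)$. The leading terms of the $\tau_i$ span a Lagrangian subspace of $\mathcal Z$. Hence $g=\sum m_{ji}\tau_i+\cO(\s^3)$.
\end{proof}

\subsection{Proof of Proposition \ref{persist}}
We describe the error by the coordinates
\[
q_i=\cW(\tau_i^*,e),\qquad I_i=\cW(e,\tau_i),\qquad z_j=[e,\Psi_j],\qquad y_\nu=\cW(e,\Pi\mathsf h_{-\nu}),
\]
where $j\in\cJ_N$. We put $\tilde e=e-\sum q_i\tau_i$, and we denote by $y^+$ and $y^-$ the parts of $y$ with ${\rm Re}\,\nu>0$ and ${\rm Re}\,\nu<0$.

Take $e(0)=\Pi\mathsf h$, with $\mathsf h$ in the real unstable space of $\cA$. The map $\mathsf h\mapsto y^+(0)$ is an isomorphism, uniformly in $\la$, and we let $y^+(0)$ range over the ball $|y^+(0)|\le\s^{10}$. At time zero we have $\|e\|_s\le\s$ and $I=0$, while $q$, $z$ and $y^-$ are $\cO(\s^{11})$. Suppose that, on some interval $[0,t]\subset[0,\s^{-2}]$,
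\begin{equation}\label{boot}
\|u\|_s\le R,\qquad|q|\le\s^7,\qquad|I|,\ |z|,\ |y^+|,\ |y^-|\le\s^{10}.
\end{equation}

\smallskip\noindent
{\sc Step 1. Size of the error.} By \eqref{tang}, $\tilde e$ has the same coordinates $I,z,y$ as $e$ up to $\cO(\s^{30})$, and its coordinates $q$ vanish. Up to $\cO(\s)\|\tilde e\|_4$, these coordinates determine the coefficients of $\tilde e$ along all modes of wave number at most $N$. The other modes contribute $O(N^{7-s}\|\tilde e\|_s)=O(\s^{20})$ to $\|\tilde e\|_4$, by \eqref{par}. Proposition \ref{modes} and Taylor's formula now give
\begin{equation}\label{sizes}
\|\tilde e\|_4=\cO(\s^{10}),\qquad\|e\|_4=\cO(\s^7),\qquad\|\cL e\|_3=\cO(\s^{14}).
\end{equation}

\smallskip\noindent
{\sc Step 2. Evolution of the coordinates.} By \eqref{ham} and \eqref{tang} we have $\dot I=\cO(\s^{14})$, so $I=\cO(\s^{12})$. If $f$ is one of $\tau_i^*$, $\overline{\Psi_j}$, $\Pi\mathsf h_{-\nu}$, then $\cW(f,\tau_l)$ is constant in time. Hence $\cW(\cL f,\tau_l)=\cO(\s^{30})$, and
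\[
\frac d{dt}\cW(e,f)=\cW(\tilde e,\cL f)+\cO(\s^{14}).
\]
We use \eqref{sizes}, \eqref{floq} and the relation $\cL\Pi\mathsf h_{-\nu}=\nu\Pi\mathsf h_{-\nu}+\cO(\s)$. With $M=(M_{jl})_{j,l\in\cJ_N}$, this gives
\begin{equation}\label{odes}
\dot q=\cO(\s^{10}),\qquad\dot y_\nu=\nu y_\nu+\cO(\s^{11}),\qquad\dot z=\overline Mz+\cO(\s^{13}).
\end{equation}
In particular $q=\cO(\s^8)$ and $y^-=\cO(\s^{11})$.

\smallskip\noindent
{\sc Step 3. The wave action.} The Hermitian matrix $\mathsf G_{jl}=[\Psi_l,\Psi_j]$ equals ${\rm Id}+\cO(\s)$. We have $[\tau_i,\Psi_j]=0$, and $[v_l,\Psi_j]=\cO(\s)$ for $N<|l|\le2N$. So \eqref{ham} and \eqref{floq} give
\[
\dot{\mathsf G}=\overline M\mathsf G+\mathsf G\overline M^{\,*}+\cO(\s^3).
\]
The matrix $M$ therefore cancels in the derivative of the wave action $z^*\mathsf G^{-1}z\asymp|z|^2$:
\[
\frac d{dt}\,z^*\mathsf G^{-1}z=\cO(\s^{13})\,|z| .
\]
Integrating over a time at most $\s^{-2}$, we get $z=\cO(\s^{11})$.

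\smallskip\noindent
{\sc Step 4. Choice of the data.} We have improved the bounds on $q,I,z,y^-$ in \eqref{boot}. By Theorem \ref{local}, each solution exists and satisfies \eqref{boot} until one of three events occurs: $t=\s^{-2}$, $\|u\|_s=R$, or $|y^+|=\s^{10}$. If for some $\mathsf h$ one of the first two occurs first, or together with the third, the proposition follows from \eqref{sizes}. This is the case if there are no hyperbolic modes.

Otherwise every solution first reaches the sphere $|y^+|=\s^{10}$. On this sphere $\frac d{dt}|y^+|>0$ by \eqref{odes}, so the hitting time is continuous in $\mathsf h$. As in Wa\.zewski's principle, the hitting point defines a retraction of the ball onto its boundary. This contradicts Brouwer's theorem. \qed

\section{Growth of Sobolev norms}\label{sec:growth}

We now show that compression of the surface forces growth of Sobolev norms for nearby solutions.

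\begin{lemma}{\bf (Amplification of a wave packet)}\label{packet}
Let $s\ge16$, and let $u$ be a smooth solution of \eqref{WW} on $[0,T]$ with $\sup\|u\|_s<R$. Let $x(t,y)$ be its particle flow and $\ell=\min_y\pa_yx(T,y)$. There is $c_1>0$, depending only on $s$ and on upper bounds for $|B|$, $\mathfrak a$ and $1/\mathfrak a$, with the following property. If $r>0$ and $c_1r\ell^{-s}>2R$, there are smooth solutions $u_n$ on intervals $[0,T_n]\subset[0,T]$ with
\[
\|u_n(0)-u(0)\|_s\le r,\qquad\|u_n(T_n)\|_s=R,\qquad\sup_{[0,T_n]}\|u_n-u\|_{s-1}\to0\quad\text{as }n\to\infty .
\]
\end{lemma}

\begin{proof}
In this proof $u$ is fixed, $n\to\infty$, and $O(\cdot)$ may depend on $u$. We use \eqref{good} and \eqref{lin} with $X=x(t,y)$. The energy $\int p^2\zeta^2+w|D|w$ shows that the flow of \eqref{lin} is bounded on $L^2\times\dot H^{1/2}$. Put
\[
\Theta=\int_0^tp\,dt',\qquad w_n=n^{-1/2}A\,e^{\ii(ny-n^{1/2}\Theta)},\qquad\zeta_n=-p^{-2}\pa_tw_n,
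\]
where $A$ solves $(A/p)_t+A_t/p=\ii\Theta_yA$. Then $|A|^2/p$ is independent of $t$, and $(\zeta_n,w_n)$ solves \eqref{lin} up to $O(n^{-1/2})$ in $L^2\times\dot H^{1/2}$. We remove the average of $\zeta_n$, which is $O(n^{-\infty})$. We choose $A(0)$ smooth, of norm one in $L^2$, and supported where $\pa_yx(T,y)\le2\ell$.

Let $u_n(0)-u(0)$ correspond to $c_2rn^{-s}\,{\rm Re}(\zeta_n,w_n)(0)$. Its $H^s$ norm is at most $r$ for large $n$, if $c_2$ is small in terms of the bounds on $B$ and $1/\mathfrak a$. Decreasing $r$ and $c_2$ only affects $c_1$ through the product $c_2r$; if $\|u_n(0)\|_s\ge R$, we scale the perturbation down until equality holds and take $T_n=0$. Otherwise let $T_n\le T$ be the maximal time up to which $\|u_n\|_s\le R$. On $[0,T_n]$ the difference $e_n=u_n-u$ solves the linearized equation with an error bounded in $H^3$ by
\[
O(\|e_n\|_4^2)=O(\|e_n\|_0^{3/2}),
\]
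where we interpolated with $\|e_n\|_s\le2R$. A continuity argument shows that $e_n$ corresponds to $c_2rn^{-s}\,{\rm Re}(\zeta_n,w_n)+O(n^{-s-1/2})$ in $L^2\times\dot H^{1/2}$. By interpolation, $\|e_n\|_{s-1}=O(n^{-1})$.

Suppose that $T_n=T$. As a function of $x$, the elevation $\zeta_n/\pa_yx$ at time $T$ oscillates with local wave number at least $(1-o(1))n/2\ell$. The square of its $L^2$ norm tends to
\[
\int\frac{|A(T)|^2}{p(T)^2\,\pa_yx}\,dy=\int\frac{|A(0)|^2}{\sqrt{\mathfrak a(0)\,\mathfrak a(T)\,\pa_yx}}\,dy\ \ge\ \frac1{2\sup\mathfrak a},
\]
since $\ell\le1$. Projecting on wave numbers larger than $n/3\ell$, we find $\|e_n(T)\|_s\ge c_1r\ell^{-s}>2R$ for large $n$, which is a contradiction. So $T_n<T$, and $\|u_n(T_n)\|_s=R$ by Theorem \ref{local}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{time}}]
By Proposition \ref{generic} it suffices to treat a Diophantine parameter $a_0$. Given a small $\delta$, choose $d$ so that $\la$ lies between $C_0\delta^{-2}$ and $2C_0\delta^{-2}$, where $C_0$ is a large constant. Let $a$ be given by Proposition \ref{compress}, and $u$ and $T$ by Proposition \ref{persist}. Then $T\le\s^{-2}=\la^{4s}\le\delta^{-9s}$. We have
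\[
\|S_a-S_{a_0}\|_s\lesssim\la^{-1/2},\qquad\|v^\app\|_s=\cO(\s)\la^s\le\la^{-1},\qquad\|e\|_{s-1}\lesssim\s^{6/s}\le\la^{-1},
\]
the last bound by interpolation. So the first inequality in \eqref{growth} and the inequality \eqref{close} hold for $u$ and $S_{a_0}$, with $\delta/2$ in place of $\delta$.

If $\|u(T)\|_s=R$, we are done. Otherwise $T=\s^{-2}$, and Proposition \ref{compress} gives $\ell\le e^{-\la}$. The functions $B$ and $\mathfrak a$ depend continuously on $u\in H^4$, so $|B|$, $\mathfrak a$ and $1/\mathfrak a$ are bounded independently of $\la$. For small $\delta$ we can therefore apply Lemma \ref{packet} with $r=\delta/2$, and $u_n$ is the required solution for large $n$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
The map $a\mapsto S_a$ is continuous in $H^s$, and Diophantine parameters are dense. Choose one of them, $a_0$, with $\|S_{a_0}-S_a\|_s\le\delta/2$. Then apply Theorem \ref{time} at $a_0$ with $\min(\delta/2,\delta_0)$ in place of $\delta$.
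\end{proof}

\appendix
\section{Almost every Stokes wave is Diophantine}\label{app}

We prove Proposition \ref{generic} by analytic continuation from small amplitude.

\subsection{Analytic dependence}
Let $z(\xi)$ be the conformal parametrization of the surface. In this coordinate the particles move with velocity $-\mathsf b$, where $\mathsf b=c/|z'|^2$, and $\cA$ is conjugate to
\[
(\zeta,w)\mapsto\Big(\pa_\xi(\mathsf b\zeta)+|D|w,\ \ \mathsf b\,\pa_\xi w-\frac{\mathfrak a}{{\rm Re}\,z'}\zeta\Big),\qquad\mathfrak a=1+\mathsf b\,\pa_\xi(\mathsf b\,{\rm Im}\,z').
\]
By Theorem \ref{branch}(3) and Lemma \ref{large}, this is locally an analytic family of operators with compact resolvent, in the sense of \cite{Kato}. Computing the integrals \eqref{numbers} in the variable $\xi$, we see that $\rho,\pp,\kappa,\Gamma$ are locally analytic too. The local parameters overlap. So a quantity of this kind which is constant on some interval is constant on the whole branch.

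\subsection{Conditions (D1) and (D3)}
By Theorem \ref{branch}(2), $c$ is not constant, and
\[
B_0=a\sin x+O(a^2),\qquad U=1-a\cos x+O(a^2),\qquad\int_\T U\,dx=2\pi+O(a^3).
\]
We have $\mathfrak a=1-U\pa_xB_0$ and $\langle p^2\rangle=\frac{\rho^2}{2\pi}\int\mathfrak aU^{-2}dx$. It follows that
\begin{equation}\label{small}
\rho=1-\tfrac12a^2+O(a^3),\quad p=1+O(a^2),\quad\pp=1+O(a^3),\quad\Gamma=2a+O(a^2).
\end{equation}
So $\pp/\rho$ is not constant, and $\Gamma$ is not identically zero.

Next, $\kappa=0$ at $a=0$. We show that $\kappa>0$ for $a>0$, that is, that $p$ is not constant. Euler's equation along a surface particle reads $\rho^2\mathsf z''+\ii=\ii p^2\mathsf z'$. If $p$ were constant, we would get $\mathsf z'=1+Ce^{\ii n\al}$, with $n$ a positive integer and $0<|C|<1$. The conjugate velocity $-\rho\,\overline{\mathsf z'}$ extends to a bounded periodic holomorphic function in the fluid. The same is then true of $E=e^{-\ii n\al}$. The identity
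\[
(E+C)\frac{dE}{d\mathsf z}=-\ii nE^2
\]
holds on the surface, hence in the fluid and at infinite depth. By the argument principle, $E$ takes the value $-C$ at one of these points. This gives $C=0$, a contradiction. So $\kappa/\rho$ is not constant, and (D1) fails only on a countable set.

Consider a compact interval where $\pa_a(\pp/\rho)\ne0$. For large $|j|+|l|$, the derivative of $(\Lambda(j)+\Lambda(l))/\rho$ has modulus $\asymp(|j|+|l|)^{1/2}$. So the inequality in (D3) fails on a set of measure $O((|j|+|l|)^{-3})$. These measures are summable, and (D3) holds almost everywhere by the Borel--Cantelli lemma.

\subsection{Condition (D2) at small amplitude}
Here we use the integrable normal form of \cite{DZ,CW}, in the form given in \cite[Theorem 1.1 and Section 7.1]{BFP}. A formal symplectic transformation, commuting with translations, reduces the Hamiltonian to $\sum|j|^{1/2}I_j+H^{(4)}(I)$ up to terms of degree five, where the $I_j$ are the actions. The terms of $H^{(4)}$ which contain $I_1$ are
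\[
\frac1{4\pi}I_1^2+\frac1\pi I_1\sum_{j\ne1}jI_j .
\]
The Stokes wave corresponds to $I_1=\pi a^2+O(a^3)$. In its frame, the mode $j\ne0,1$ therefore has frequency
\begin{equation}\label{smallfreq}
|j|^{1/2}+\frac{jI_1}\pi-jc+O(a^3)=|j|^{1/2}-j\big(1-\tfrac12a^2\big)+O(a^3).
\end{equation}
At each order this computation involves only trigonometric polynomials, so it yields approximate eigenfunctions with error $O(a^3)$. At $a=0$ the eigenvalues are semisimple, and $0$ has multiplicity two. By perturbation theory, the eigenvalues issuing from any fixed nonzero eigenvalue are given by \eqref{smallfreq}, multiplied by $\mp\ii$.

The coefficients of $a^0$ and $a^2$ determine $j$ and the sign. So for small $a>0$ these eigenvalues are simple. By \eqref{small} they also differ from $\ii m\rho$, for any fixed $m\in\Z$.

\subsection{Condition (D2) along the branch}
For $m\ne0$, the analytic Fredholm theorem now shows that $\ii m\rho$ is an eigenvalue only for isolated values of $a$.

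The eigenvalue $0$ has multiplicity at least two where $\pa_ac\ne0$, and hence everywhere. Call $(a,\nu)$ \emph{degenerate} if $\nu\ne0$ is a multiple eigenvalue, or if $\nu=0$ has multiplicity at least three. Near any point $(a_1,\nu_1)$ the eigenvalues are the roots of a monic polynomial $\mathcal Q(a,\nu)$ with analytic coefficients. The degenerate pairs are the multiple roots of $\mathcal Q$ if $\nu_1\ne0$, and of $\mathcal Q/\nu$ if $\nu_1=0$.

Suppose that uncountably many $a$ carry a degenerate pair. Then one of the corresponding discriminants vanishes identically, and there is a continuous curve $(a,\nu(a))$ of degenerate pairs. We continue it towards $a=0$. If $\nu(a)$ stays bounded as $a\downarrow a_1$, it converges to an eigenvalue. The discriminant at the limit point vanishes identically, so the curve extends beyond $a_1$.

Moreover $\nu(a)$ cannot become unbounded. By Lemma \ref{large}, $\ii\nu/\rho$ stays within $o(1)$ of the points $\pm(\Lambda(j)/\rho-j)$. For large $|n|$, the interval $[n,n+1]$ contains at most four of these points, and they move with speed $O(|n|^{1/2})$. Crossing this interval therefore takes a parameter interval of length $\gtrsim|n|^{-1/2}$, and these lengths are not summable.

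So the curve reaches $a=0$, which contradicts the previous subsection. Hence (D2) fails only on a countable set, and Proposition \ref{generic} is proved. \qed

\end{document}
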